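\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Simple AH algebras with the same invariants]{On simple AH algebras with the same Elliott invariant, Cuntz semigroup and theory}
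\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Classification of C*-algebras; Elementary equivalence; Cuntz semigroup; Borel reducibility}

\begin{abstract}
We associate to every nonempty compact metrizable space a simple unital AH algebra with a unique trace, from which the space can be recovered. All these algebras have the same Elliott invariant, the same Cuntz semigroup and the same first-order theory. This answers a question of Farah in the negative, and shows that the isomorphism problem which these invariants leave open is as complicated as that of all separable C*-algebras.
\end{abstract}

\maketitle

\section{Introduction}

The classification of simple nuclear C*-algebras began with Glimm's work on UHF algebras~\cite{Glimm}. Its basic tool, Elliott's intertwining, is a back-and-forth argument of the kind familiar from model theory. This connection was made precise in~\cite{EFHKKL} and~\cite{Masumoto}, where UHF algebras were obtained as Fraïssé limits; in the latter paper they arise from matrix-valued functions on cubes and diagonalizable maps between them. Today it is known that the unital simple separable nuclear C*-algebras which satisfy the UCT and absorb the Jiang--Su algebra $\mathcal{Z}$ are classified by the Elliott invariant, which consists of the ordered K-theory with the class of the unit, the traces, and their pairing (see~\cite{CGSTW}).

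Without $\mathcal{Z}$-stability this is false. Building on Villadsen's use of characteristic classes~\cite{Villadsen1,Villadsen2}, Rørdam~\cite{RordamActa} and Toms~\cite{Toms} found non-isomorphic simple nuclear C*-algebras with the same Elliott invariant. Toms's algebras even agree on every continuous homotopy invariant functor. Two ways of enlarging the invariant have been proposed since then. One is to add the Cuntz semigroup (see~\cite{ElliottToms}). It distinguishes Toms's algebras, as well as the uncountable family of Hirshberg and Phillips~\cite{HirshbergPhillips}, and according to recent work it also detects $\mathcal{Z}$-stability (\cite{OpenAI}; see also~\cite{EHSSTW}). The other is to add the theory of the algebra in the logic of metric structures, which also distinguishes the examples of Rørdam and Toms. Farah asked whether unital simple separable nuclear C*-algebras with the same Elliott invariant and the same theory must be isomorphic (\cite{FarahICM}; see also~\cite{FHLRTVW}).

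How much information an invariant loses can be measured by Borel reducibility. The isomorphism relation of separable C*-algebras is reducible to an orbit equivalence relation of a Polish group~\cite{EFPRTT}. Sabok~\cite{Sabok}, strengthening~\cite{FTT1}, proved that it is the most complicated such relation, already for simple AI algebras. However, his algebras are classified by the Elliott invariant, and all of their complexity lies in the simplex of traces. Likewise, the elementarily equivalent non-isomorphic AF algebras of~\cite{Carlson} are distinguished by K-theory. These results therefore say nothing about algebras with a given Elliott invariant.

Here we show that the two proposals fail together, and in the strongest sense available. To each nonempty compact metrizable space $Z$ we associate, in a Borel way, a simple unital AH algebra $A_Z$ with a unique trace, so that $A_Z$ is isomorphic to $A_{Z'}$ exactly when $Z$ is homeomorphic to $Z'$. Nevertheless, the Elliott invariant, the Cuntz semigroup, the theory, and the values of all continuous homotopy invariant functors are independent of $Z$ (Theorem~\ref{thm:main}). By a theorem of Zielinski~\cite{Zielinski}, it follows that classifying these algebras is as hard as classifying all separable C*-algebras (Corollary~\ref{cor:complete}).

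The main idea is the following. We let a sequence of connected spaces, each carrying a sign, accumulate at prescribed positions in the Hilbert cube. We then make the algebra simple by adding point evaluations twisted by line bundles. Euler classes prevent the added summands from absorbing anything, so the connected spaces can be found again in the ordered $K_0$-group, and their asymptotic positions can be read off from Cuntz comparison. Changing a sign amounts to complex conjugation on a wedge summand, which the Cuntz semigroup cannot see. An isomorphism must nevertheless preserve the signs, because $-\id$ on $H^2(\T^3)$ is not the exterior square of a real matrix. Thus the positions are invisible to homotopy invariants and the signs are invisible to the Cuntz semigroup, while the algebra remembers where the positive signs accumulate.

Several ingredients come from earlier work. Twisted point evaluations are due to Villadsen~\cite{Villadsen2}. For Villadsen algebras of the untwisted type, independence of the evaluation points was proved by Elliott, Li and Niu~\cite{ELN}. Matching eigenvalues by the marriage theorem is a standard device, used for instance in~\cite[Section~5]{Masumoto}. It is well known that the Cuntz semigroup does not distinguish an algebra from its opposite (see~\cite{PhillipsViola}). Closed sets are coded as limits of isolated points in~\cite{Zielinski}, and our last step adapts the method of pairs of structures~\cite{AshKnight}.

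The algebras are constructed in Section~\ref{sec:systems}. In Section~\ref{sec:invariants} we compare their homotopy invariants and Cuntz semigroups. Section~\ref{sec:kernel} describes the classes of trace zero in $K_0$, and Section~\ref{sec:signs} uses these to recover the signs and the positions. The main theorem is proved in Section~\ref{sec:spaces}.

\section{Twisted diagonal systems}\label{sec:systems}

In this section, we define our inductive systems and show that their limits do not depend on auxiliary choices.

We write $\N=\{1,2,\dots\}$ and denote by $Q$ the Hilbert cube $[0,1]^{\N}$, with a compatible metric $\dist\le 1$. A trace always means a tracial state. The following data are fixed throughout the paper.
\begin{itemize}[leftmargin=*]
\item A partition of $\N$ into consecutive intervals $N_1,N_2,\dots$ with $|N_k|=k+k^2$. We put $\beta(n):=k$ for $n\in N_k$.
\item A basis $\omega_1,\omega_2,\omega_3$ of $H^2(\T^3;\Z)$, and pairwise disjoint infinite sets $J_{k,i}$ of even numbers ($k\in\N$, $i=1,2,3$) with $\min J_{k,i}\ge k$. We put $\lambda_{k,m}:=\omega_i$ if $m\in J_{k,i}$, and $\lambda_{k,m}:=0$ if there is no such $i$.
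\item The numbers $r_m:=(m+1)!$ for $m\ge0$ and $d_m:=r_m-r_{m-1}=mr_{m-1}$ for $m\ge1$, and the spaces
\[
Y_m:=(S^2)^{d_1}\times\dots\times(S^2)^{d_m},
\]
where $Y_0$ is a point. We regard $S^2$ as the Riemann sphere and take $o=(0,\dots,0)$ as the base point. The bonding map $Y_{m+1}\to Y_m$ forgets the last $d_{m+1}$ coordinates and squares the others. We denote by $\ell_m\in H^2(Y_m;\Z)$ the sum of the generators of the last $d_m$ spheres, so that $\ell_m^{d_m}\ne0$.
\end{itemize}

A \emph{pattern} is a pair $(x,s)$ of sequences $x\in Q^{\N}$ and $s\in\{\pm1\}^{\N}$. Given a pattern, set
\[
K_x:=(Q\times\{0\})\cup\{(x_n,1/n)\mid n\in\N\}\subseteq Q\times[0,1].
\]
We write $Q$ for $Q\times\{0\}$ and $n$ for $(x_n,1/n)$. The compact metrizable space $X_m$ is obtained from $K_x\times Y_m$ in two steps. First, for each of the finitely many $n$ with $\beta(n)\le m$, attach a copy $W^n_m$ of $\T^3\times Y_m$ by identifying $(1,o)$ with $(n,o)$. Next, add an isolated point $*$. The connected components of $X_m$ are $Q\times Y_m$ and the clopen sets
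\[
X^0_m:=\{*\},\qquad X^n_m:=(\{n\}\times Y_m)\cup W^n_m\quad(n\ge1),
\]
where $W^n_m$ is omitted if $\beta(n)>m$. The bonding map of $Y_{m+1}$ induces a surjection $X_{m+1}\to X_m$, if we agree that $W^n_{m+1}$ is collapsed to the point $(n,o)$ when $\beta(n)=m+1$. These surjections and their compositions are all denoted by $p$.

For $m\ge1$, let $E_m$ be the Hermitian line bundle on $X_m$ described as follows. On $K_x\times Y_m$ it is pulled back from the line bundle on $Y_m$ with first Chern class $\ell_m$, and on $W^n_m$ its first Chern class is
\[
s(n)\,(\ell_m+\lambda_{\beta(n),m}).
\]
We use the same models for all $n$ with the same $\beta(n)$ and $s(n)$. Pullbacks of $E_m$ by $p$ are still denoted by $E_m$. Let $\xi_0$ be the trivial line bundle on $X_0$, and put
\[
\xi_m:=p^*\xi_{m-1}\oplus(\mathbb{C}^{d_m}\otimes E_m),\qquad A_m:=\Gamma(X_m,\operatorname{End}\xi_m).
\]
The rank of $\xi_m$ is $r_m$. We write $A^n_m$ for the direct summand of $A_m$ over $X^n_m$.

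\begin{dfn}\label{dfn:admissible}
For each $m\ge0$, let $S_m$ be a tuple of $m+1$ points of $X_m$, with $S_0=(*)$. The sequence $S=(S_m)$ is said to be \emph{admissible} if
\begin{enumerate}[label=\textup{(\alph*)}]
\item for each $n\ge0$ and all sufficiently large $m$, exactly one entry of $S_m$ lies in $X^n_m$; and
\item for each $m$, the images of the entries of $S_m,S_{m+1},\dots$ are dense in $X_m$.
\end{enumerate}
For such a sequence we define unital embeddings $\varphi_m\colon A_m\to A_{m+1}$ by
\[
\varphi_m(f):=p^*f\oplus\bigl(\operatorname{diag}[f(z)\mid z\in S_m]\otimes1_{E_{m+1}}\bigr),
\]
and we denote the inductive limit by $A(x,s)$.
\end{dfn}

Here the diagonal matrix is regarded as an element of $\mathbb{M}_{d_{m+1}}$ by means of orthonormal bases of the fibres. Another choice of bases changes $\varphi_m$ only by an inner automorphism.

There is an admissible sequence which does not depend on the pattern. For $m\ge1$, take one point from each of $X^0_m,\dots,X^{m-1}_m$ and $Q\times Y_m$. To ensure (b), let this point be the image of the $m$-th term of a fixed sequence in the inverse limit of the relevant components, every tail of which is dense. We shall call this the \emph{standard} sequence.

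The composition $\varphi_{m,j}\colon A_m\to A_j$ has the form
\begin{equation}\label{eq:form}
\varphi_{m,j}(f)=p^*f\oplus\bigoplus_{i=m+1}^{j}\pi_i(f)\otimes1_{E_i},
\end{equation}
where the representations $\pi_i\colon A_m\to\mathbb{M}_{d_i}$ satisfy
\begin{equation}\label{eq:recursion}
\pi_{i+1}\simeq\bigoplus_{z\in S_i}\bigl(\ev_{p(z)}\oplus\,\pi_{m+1}\oplus\dots\oplus\pi_i\bigr)\qquad(i\ge m).
\end{equation}

\begin{lem}\label{lem:simple}
The unital AH algebra $A(x,s)$ is simple and has a unique trace.
\end{lem}

\begin{proof}
If $f\in A_m$ is nonzero, then some $\pi_i(f)$ is nonzero by (b). Hence $\varphi_{m,i}(f)$ vanishes nowhere and is full in $A_i$, which proves simplicity. The limit has a trace because every $A_m$ has one. By \eqref{eq:form}, the values of two traces of $A_j$ at $\varphi_{m,j}(f)$ differ by at most $2\|f\|r_m/r_j$, whence uniqueness.
\end{proof}

\begin{prop}\label{prop:independence}
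Up to isomorphism, $A(x,s)$ does not depend on the admissible sequence.
\end{prop}

\begin{proof}
Let $S$ and $S'$ be admissible, with connecting maps $\varphi$ and $\varphi'$. Fix $m$, a finite set $F\subseteq A_m$ and $\varepsilon>0$. For two homomorphisms on $A_m$, write $\approx$ if they agree within $\varepsilon$ on $F$ after a unitary conjugation. We claim that, for all sufficiently large $l$,
\begin{equation}\label{eq:claim}
\varphi'_{l,j}\circ\varphi_{m,l}\approx\varphi_{m,j}\qquad\text{for every }j\ge l.
\end{equation}

Fix a metric on $X_m$, and take $\delta>0$ such that $\ev_w\approx\ev_{w'}$ whenever $w$ and $w'$ are at distance less than $\delta$. Take $N$ so that every point outside $X^0_m,\dots,X^N_m$ is within $\delta/3$ of $Q\times Y_m$. We call these $N+1$ components and the complement of their union the \emph{pieces}. Let $l$ be so large that the set $D$ of images of entries of $S_m,\dots,S_{l-1}$ is $\delta/3$-dense in $X_m$, and that for $i\ge l$ both $S_i$ and $S'_i$ have exactly one entry in each of $X^0_i,\dots,X^N_i$.

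For $w\in X_l$ we have $\ev_w\circ\varphi_{m,l}\simeq\ev_{p(w)}\oplus\,\varrho$, where $\varrho$ does not depend on $w$ and contains $\bigoplus_{v\in D}\ev_v$. Suppose that $w$ and $w'$ lie over the same piece. Then there are distinct $v_1,\dots,v_k\in D$ such that consecutive terms of $p(w),v_1,\dots,v_k,p(w')$ are within $\delta$. Comparing $(p(w),v_1,\dots,v_k)$ with $(v_1,\dots,v_k,p(w'))$, we obtain
\[
\ev_w\circ\varphi_{m,l}\approx\ev_{w'}\circ\varphi_{m,l}.
\]
Now let $\pi_i$ and $\pi'_i$ be the representations of $A_l$ which occur in $\varphi_{l,j}$ and $\varphi'_{l,j}$. By \eqref{eq:recursion} and induction, they contain the same number of point evaluations over each piece. Therefore $\pi'_i\circ\varphi_{m,l}\approx\pi_i\circ\varphi_{m,l}$ by some unitary $u_i$, and $1\oplus\bigoplus_i u_i\otimes1$ witnesses \eqref{eq:claim}.

The same claim holds with $S$ and $S'$ exchanged. We can thus choose $m_1<m_2<\cdots$ inductively so that the maps
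\[
\varphi_{m_1,m_2},\quad\varphi'_{m_2,m_3},\quad\varphi_{m_3,m_4},\quad\dots,
\]
corrected by inner automorphisms, form an approximate intertwining of the two systems. Indeed, the triangle starting at $m_k$ only requires $m_{k+1}$ to be large in terms of a finite set and a tolerance already chosen, and it puts no condition on $m_{k+2}$. The limits are isomorphic by \cite[Section~2.3]{RordamBook}.
\end{proof}

\begin{cor}\label{cor:isomorphism}
Let $(x,s)$ and $(x',s')$ be patterns. Suppose that $H$ is a homeomorphism of $Q$ and $\sigma$ is a permutation of $\N$ such that $\beta\circ\sigma=\beta$, $s'\circ\sigma=s$ and $\dist(H(x_n),x'_{\sigma(n)})\to0$. Then $A(x,s)\simeq A(x',s')$.
\end{cor}

\begin{proof}
Together, $H$ and $\sigma$ define a homeomorphism $K_x\to K_{x'}$. It induces homeomorphisms of the spaces $X_m$ which respect $p$ and the bundles $E_m$, and which carry admissible sequences to admissible sequences.
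\end{proof}

\section{Homotopy invariants and Cuntz semigroups}\label{sec:invariants}

In this section, we show that homotopy invariants do not depend on the positions and that the Cuntz semigroup does not depend on the signs. A functor on C*-algebras is called \emph{continuous} if it commutes with sequential inductive limits.

Fix $s$ and use the standard sequence. Repeating the construction with a point in place of $Q$, we obtain an algebra $A^\circ=\varinjlim A^\circ_m$ with a unique trace, which does not depend on $x$. Collapsing $Q\subseteq K_x$ to a point gives compatible unital embeddings $A^\circ_m\to A_m$.

\begin{prop}\label{prop:homotopy}
The embedding $A^\circ\to A(x,s)$ induces an isomorphism under every continuous homotopy invariant functor, and an isomorphism of the Elliott invariants.
\end{prop}

\begin{proof}
Fix $m$, and let $N$ be so large that $\beta(n)>m$ for $n>N$. Consider the elements of $A_m$ whose restrictions to $\{n\}\times Y_m$ and to $\{x_n\}\times Y_m\subseteq Q\times Y_m$ coincide for all $n>N$. These form a subalgebra isomorphic to
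\[
\bigl(C(Q)\otimes\Gamma(Y_m,\operatorname{End}\xi_m)\bigr)\oplus A^0_m\oplus\dots\oplus A^N_m .
\]
The subalgebras increase with $N$ and have dense union. The same holds for $A^\circ_m$, with $\mathbb{C}$ in place of $C(Q)$. Since $Q$ is contractible, the first assertion follows by taking the limit in $N$ and then in $m$. It applies to $K_1$ and to the Murray--von Neumann semigroup. As the embedding is unital and both algebras have a unique trace, the second assertion follows as well.
\end{proof}

As in \cite{FTT1}, we code a C*-algebra with a generating sequence by the norms of the $*$-polynomials in the generators with coefficients in $\mathbb{Q}(i)$. The codes form a standard Borel space.

\begin{lem}\label{lem:borel}
For fixed $s$, the assignment $x\mapsto A(x,s)$ is Borel.
\end{lem}

\begin{proof}
The algebra $A_m$ is generated by $A^\circ_m$ and the central copy of $C(Q)$ given by the maps $X_m\setminus\{*\}\to K_x\to Q$. Fix dense sequences in $C(Q)$ and in each $A^\circ_m$, and use their images as generators. A $*$-polynomial in them lies in some $A_j$. Its norm is the supremum of its norms at the points of fixed countable dense subsets of $Q\times Y_j$ and of the $X^n_j$. Each of these norms is continuous in $x$.
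\end{proof}

We write $\precsim$ for Cuntz subequivalence, and use two facts from \cite[Section~2]{RordamUHF} about positive elements $a$ and $a'$. First,
\begin{equation}\label{eq:perturbation}
\|a-a'\|<\varepsilon\le t\quad\Longrightarrow\quad(a-t)_+\precsim(a'-t+\varepsilon)_+ .
\end{equation}
Second, if $a\precsim a'$ and $\varepsilon>0$, then there are $\delta>0$ and $v$ such that $v^*v=(a-\varepsilon)_+$ and $vv^*$ lies in the hereditary subalgebra generated by $(a'-\delta)_+$. Let $\mathbb{K}$ denote the compact operators on $\ell^2$. Entrywise complex conjugation induces an automorphism of $\Cu(C(X))$ for every compact space $X$. It preserves the rank at each point and sends a line bundle to its dual.

\begin{lem}\label{lem:wedge}
Let a compact space $X$ be the union of closed sets $X'$ and $X''$ with $X'\cap X''=\{w\}$. Then restriction is an order embedding
\[
\Cu(C(X))\to\Cu(C(X'))\oplus\Cu(C(X'')),
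\]
and its image is invariant under conjugation in the second summand.
\end{lem}

\begin{proof}
Suppose that $a,a'\in C(X,\mathbb{K})_+$ satisfy $a\precsim a'$ on $X'$ and on $X''$. Given $\varepsilon>0$, take $v'$ and $v''$ as above on the two sets, with a common $\delta$. The operators $v'(w)$ and $v''(w)$ have the same modulus, and their ranges lie in the range of $(a'(w)-\delta)_+$, which is finite-dimensional. Hence $v''(w)=e^{ih_0}v'(w)$ for a self-adjoint operator $h_0$ on that range. Lift $h_0$ to a self-adjoint element $h$ of the hereditary subalgebra generated by $(a'-\delta)_+|_{X'}$. Then $e^{ih}v'$ and $v''$ glue to an element $v$ with $v^*v=(a-\varepsilon)_+$. With $f(t):=\min\{t/\delta,1\}$ we have $f(a')v=v$, so $(a-\varepsilon)_+=v^*f(a')v\precsim a'$. This proves $a\precsim a'$.

For the second assertion, given $a$, choose a unitary $u$ on $\ell^2$ with $u\overline{a(w)}u^*=a(w)$, and glue $a|_{X'}$ to $u\bar au^*|_{X''}$.
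\end{proof}

\begin{prop}\label{prop:cuntz}
For any $x$, $s$ and $s'$, there is an isomorphism $\Cu(A(x,s))\simeq\Cu(A(x,s'))$ preserving the class of the unit.
\end{prop}

\begin{proof}
The two systems have the same spaces $X_m$, and we use the same admissible sequence for both. By Morita equivalence, $\Cu(A_m)$ is identified with $\Cu(C(X_m))$, and $\varphi_m$ induces
\begin{equation}\label{eq:cu}
[a]\longmapsto p^*[a]+\Bigl(\sum_{z\in S_m}\rk a(z)\Bigr)[E_{m+1}].
\end{equation}
By Lemma~\ref{lem:wedge}, there is an automorphism $\Theta_m$ of $\Cu(C(X_m))$ which is conjugation on those $W^n_m$ with $s(n)\ne s'(n)$ and the identity on the rest of $X_m$. It preserves ranks, and it sends $[E_m]$ to the corresponding class for $s'$.

Moreover, $\Theta_{m+1}\circ p^*=p^*\circ\Theta_m$. By the same lemma, this can be checked separately on $\{*\}$, on $K_x\times Y_{m+1}$ and on each $W^n_{m+1}$. The only case which needs comment is $\beta(n)=m+1$. There $p^*a$ is constant on $W^n_{m+1}$, so its class is invariant under conjugation.

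Thus the $\Theta_m$ intertwine the maps \eqref{eq:cu} of the two systems. Since $\Theta_0=\id$ and $\Cu$ is continuous~\cite{CEI}, we obtain the required isomorphism.
\end{proof}

\section{Classes of trace zero}\label{sec:kernel}

In this section, we find the components $X^n_m$ inside the ordered K-theory. Fix a pattern, write $A=A(x,s)$, and let $\tau$ be its trace. The letter $M$ stands for either a point or the torus $\T^2$.

An element $y$ of $K_0(C(M)\otimes A)$ is represented by classes $y_m\in K^0(M\times X_m)$, defined for large $m$. It is positive if and only if $y_m$ is the class of a vector bundle for all large $m$. The map $\varphi_m$ induces $p^*$ on $K^1(X_m)$, and it is given by the formula \eqref{eq:cu} on $K^0(X_m)$. By the proof of Proposition~\ref{prop:homotopy}, a class in $K^0(X_m)$ is the same thing as an eventually constant sequence of classes on the spaces $X^n_m$, $n\ge0$. We write $\rk_n$ for the rank on $X^n_m$.

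The spaces $M\times X^n_m$ are built from spheres by products and wedges. Hence their cohomology is torsion-free, and the Chern character identifies their K-theory with their integral cohomology. We make this identification. Note that $p^*$ is injective on these groups.

\begin{lem}\label{lem:kernel}
The kernel $I$ of $\tau_*\colon K_0(A)\to\mathbb{R}$ is the inductive limit, along the maps $p^*$, of the groups
\[
\Bigl\{g\in K^0(X_m)\Bigm|\rk_ng=0\text{ for almost all }n,\quad\sum_{n\ge0}\rk_ng=0\Bigr\}.
\]
\end{lem}

\begin{proof}
Let $g\in K_0(A)$. For large $m$ we have $\rk_ng_m=t_m+c(n)$, where $t_m\in\Z$ and $c$ is a finitely supported function independent of $m$. Put $C:=\sum_nc(n)$. By Definition~\ref{dfn:admissible}(a), the coefficient of $[E_{m+1}]$ in \eqref{eq:cu} is eventually $(m+1)t_m+C$. Therefore $t_{m+1}=(m+2)t_m+C$, and
\[
\tau_*(g)=\lim_j\frac{t_j}{r_j}=\frac{t_m}{r_m}+C\sum_{j>m}\frac1{r_j}
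\]
for large $m$. Since $r_m\sum_{j>m}1/r_j\to0$ and $t_m$ is an integer, $\tau_*(g)$ vanishes exactly when $C=0$ and $t_m=0$ for large $m$. In that case $g_{m+1}=p^*g_m$ eventually. Conversely, the pullbacks of a class in the displayed group eventually form a compatible sequence, again by (a), and they define an element of trace zero.
\end{proof}

In particular, an element of $I$ is determined by its restrictions to the $X^n_m$ with $n\ge1$. For $n\ge1$, let $I_n\subseteq I$ consist of the elements which vanish outside $X^n_m\cup\{*\}$. We identify $I_n$ with $\varinjlim_mK^0(X^n_m)$; the value at $*$ is always understood to be minus the rank.

The external product gives a decomposition
\begin{equation}\label{eq:kunneth}
K_0(C(\T^2)\otimes A)=K_0(A)\oplus t_1K_1(A)\oplus t_2K_1(A)\oplus t_1t_2K_0(A),
\end{equation}
natural in $A$, where $t_1,t_2$ now denote the standard generators of $H^1(\T^2;\Z)$.

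\begin{dfn}
Put $I(\mathrm{pt}):=I$, and let $I(\T^2)$ consist of the elements of \eqref{eq:kunneth} whose first and last components lie in $I$. Define
\[
P(M):=\{y\in I(M)\mid y+q\ge0\text{ for every nonzero }q\in K_0(A)^+\},
\]
and write $P$ for $P(\mathrm{pt})$.
\end{dfn}

Every $y\in I(M)$ satisfies $y_{m+1}=p^*y_m$ for large $m$. The sets $P(M)$ are preserved by isomorphisms of the algebras. Also, $P$ is closed under addition: if $y\in P$ and $q$ is nonzero and positive, then $y+q$ is positive and has nonzero trace.

The next lemma is a form of Villadsen's Euler class obstruction.

\begin{lem}\label{lem:euler}
Let $n\ge1$ and $y\in K^0(M\times X^n_m)$, and let $\mu_i$ be integers with $0\le\mu_i\le d_i$ for $m<i\le j$. Suppose that $p^*y+\sum_i\mu_i[E_i]$ is the class of a vector bundle on $M\times X^n_j$. Then $\rk y\ge0$, and $c_k(y)=0$ for all $k>\rk y$.
\end{lem}

\begin{proof}
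Let $V$ be $\{n\}\times Y_m$, or $W^n_m$ if the latter is present. Cohomology classes on $M\times X^n_m$ are determined by their restrictions to these spaces $M\times V$. Let $k\ge0$ be the largest integer with $c_k(y|_{M\times V})\ne0$. It suffices to show that $k\le\rk y$.

The corresponding subspace of $X^n_j$ is $V\times\prod_{m<i\le j}(S^2)^{d_i}$. On it we have $c_1(E_i)=\pm2^{j-i}\ell_i+v_i$ with $v_i\in H^2(V;\Z)$. The Chern class of $p^*y+\sum_i\mu_i[E_i]$ with index $k+\sum_i\mu_i$ is therefore
\[
p^*c_k(y)\prod_i\bigl(\pm2^{j-i}\ell_i+v_i\bigr)^{\mu_i}.
\]
Its component of highest degree in the new spheres is a nonzero multiple of $p^*c_k(y)\prod_i\ell_i^{\mu_i}$, which is nonzero by the Künneth formula. The Chern classes of a vector bundle vanish above its rank, so $k+\sum_i\mu_i\le\rk y+\sum_i\mu_i$.
\end{proof}

\begin{lem}\label{lem:cone}
Let $n\ge1$.
\begin{enumerate}[label=\textup{(\roman*)}]
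\item If $y\in P(M)$, then for large $m$ the restriction of $y_m$ to $M\times X^n_m$ has non-negative rank, and its Chern classes vanish above its rank.
\item Let $\eta$ be a vector bundle on $M\times X^n_m$ which is trivial on each $M\times\{w\}$. The class which is $[\eta]$ on $M\times X^n_m$, is $-\rk\eta$ on $M\times\{*\}$, and is zero elsewhere defines, through its pullbacks, an element of $P(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $m$ such that $y_j=p^*y_m$ for $j\ge m$, and let $q$ be the class of a rank one projection in $A^0_m$. By \eqref{eq:form}, the restriction of $q_j$ to $X^n_j$ is $\sum_{m<i\le j}\mu_i[E_i]$ with $0\le\mu_i\le d_i$. Since $y+q\ge0$, Lemma~\ref{lem:euler} applies.

(ii) The pullbacks define an element $y\in I(M)$ by Lemma~\ref{lem:kernel}. If $q\in K_0(A)^+$ is nonzero, then $\tau_*(q)>0$, so $\rk_0q_j\to\infty$. Hence $y_j+q_j$ is the class of a vector bundle for large $j$.
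\end{proof}

Objects associated with a second pattern $(x',s')$ will be marked with a prime.

\begin{prop}\label{prop:components}
For every isomorphism $\alpha\colon A\to A'$ there is a permutation $\sigma$ of $\N$ such that $\alpha_*(I_n)=I'_{\sigma(n)}$, and $\rk_{\sigma(n)}\alpha_*(g)=\rk_ng$ for all $g\in I_n$.
\end{prop}

\begin{proof}
For $g\in P$, put
\[
\langle g\rangle:=\{h\in I\mid kg+h\in P\text{ and }kg-h\in P\text{ for some }k\in\N\},
\]
and let $\Sigma$ be the finite set of $n\ge1$ with $\rk_ng>0$. We claim that $\langle g\rangle=\bigoplus_{n\in\Sigma}I_n$.

By Lemma~\ref{lem:cone}(i), an element of $P$ with $\rk_n=0$ has no nontrivial Chern classes on $X^n_m$, so it vanishes there. If $kg\pm h\in P$ and $n\in\N\setminus\Sigma$, then $\pm\rk_nh\ge0$. Thus $g$ and $kg+h$ both vanish on $X^n_m$, and so does $h$. Conversely, let $h\in\bigoplus_{n\in\Sigma}I_n$, and represent $g$ and $h$ at some stage $m$. For large $k$ and $n\in\Sigma$, the rank of $kg\pm h$ on $X^n_m$ exceeds $\dim X^n_m$, so these classes are represented by vector bundles. Lemma~\ref{lem:cone}(ii) gives $kg\pm h\in P$, which proves the claim.

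It follows that the $I_n$ are exactly the minimal nonzero groups of the form $\langle g\rangle$. This yields $\sigma$.

Finally, the homomorphism $\rk_{\sigma(n)}\circ\,\alpha_*\colon I_n\to\Z$ is surjective and non-negative on $P\cap I_n$. Let $\theta\in I_n$ be the trivial line bundle. If $h\in I_n$ has rank zero, then there is $k$ such that $k\theta+lh\in P$ for all $l\in\Z$. Hence the homomorphism vanishes at $h$, and it must be $\rk_n$.
\end{proof}

\section{Signs and positions}\label{sec:signs}

In this section, $\alpha\colon A\to A'$ is an isomorphism and $\sigma$ is the permutation of Proposition~\ref{prop:components}. We shall show that $\sigma$ respects both halves of the patterns.

\begin{prop}\label{prop:signs}
We have $\beta\circ\sigma=\beta$ and $s'\circ\sigma=s$.
\end{prop}

\begin{proof}
For $m\ge\beta(n)$, let $T_n$ be the torus $\T^3\times\{o\}\subseteq W^n_m$. Restriction to $T_n$ defines
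\[
\res_n\colon I\to K^0(\T^3)=\Z\oplus H^2(\T^3;\Z).
\]
Together these maps give a surjection $I\to\bigoplus_nK^0(\T^3)$, which sends $I_n$ onto the $n$-th summand. An element of its kernel is, on each $X^n_m$, a combination of monomials containing the generator of at least one $S^2$. The bonding maps multiply such monomials by even numbers, so the kernel is $2$-divisible. As the target is free abelian, the kernel equals $\bigcap_k2^kI$, and it is preserved by $\alpha_*$.

Fix $n$. By the above and Proposition~\ref{prop:components}, there is a rank preserving automorphism $\Psi$ of $K^0(\T^3)$ with
\[\res_{\sigma(n)}\circ\,\alpha_*=\Psi\circ\res_n\quad\text{on }I.
\]
Let $\psi$ be its restriction to $H^2(\T^3;\Z)$.

\emph{Step 1. We have $\beta(\sigma(n))=\beta(n)$ and $\psi=s(n)s'(\sigma(n))\id$.} Put
\[
\lambda_m:=s(n)\lambda_{\beta(n),m},\qquad\lambda'_m:=s'(\sigma(n))\lambda_{\beta(\sigma(n)),m},\qquad\delta_m:=\psi(\lambda_m)-\lambda'_m .
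\]
Let $\theta_m\in K_0(A)$ be the image of the trivial line bundle on $X_m$, so that $\tau_*(\theta_m)=1/r_m$. The element $h_m:=[1]-r_m\theta_m$ has rank zero everywhere on $X_m$, and it is represented by the pullbacks of $[\xi_m]-r_m$. For $m\ge\beta(n)$ we get
\[
\res_n(h_m)=\sum_{i\le m}d_i\lambda_i .
\]
Since $\alpha_*(\theta_m)-\theta'_m\in I'$, we have $\alpha_*(h_m)-h'_m\in r_mI'$. Hence $D_m:=\sum_{i\le m}d_i\delta_i$ is divisible by $r_m$ for large $m$. Now the sequence $(\delta_m)$ is bounded in $H^2(\T^3;\Z)\simeq\Z^3$, and
\[
D_m-r_m\delta_m=D_{m-1}-r_{m-1}\delta_m=O(r_{m-1}).
\]
As this vector is divisible by $r_m$, it vanishes for large $m$. Thus $D_m=r_m\delta_m$ and $D_m=r_m\delta_{m+1}$ eventually, so $(\delta_m)$ is eventually constant. It vanishes for odd $m$, whence $\psi(\lambda_m)=\lambda'_m$ for all large $m$. Take large $m\in J_{\beta(n),i}$ for $i=1,2,3$. Then $\lambda'_m\ne0$, and the assertion follows from the disjointness of the sets $J_{k,i}$.

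\emph{Step 2. We have $\det\psi\ge0$.} Fix $m\ge\beta(n)$ and a basis $u_1,u_2,u_3$ of $H^1(\T^3;\Z)$. Regard the $u_i$ as classes on $X^n_m$ through the obvious retraction onto $T_n$. The line bundle on $\T^2\times X^n_m$ with first Chern class $t_1u_i+t_2u_j$ has Chern character
\[
1+t_1u_i+t_2u_j-t_1t_2\,u_iu_j .
\]
By Lemma~\ref{lem:cone}(ii), it defines an element $y_{ij}\in P(\T^2)$. The map $(\id\otimes\,\alpha)_*$ acts componentwise on \eqref{eq:kunneth}. So at a late stage the restriction of $(\id\otimes\,\alpha)_*(y_{ij})$ to $\T^2\times T_{\sigma(n)}$ has Chern character
\begin{equation}\label{eq:character}
1+v+t_1(w_i+z_i)+t_2(w_j+z_j)-t_1t_2\,\psi(u_iu_j).
\end{equation}
Here $v\in H^2(\T^3)$, and $w_i\in H^1(\T^3)$ and $z_i\in H^3(\T^3)$ are the components of the restriction of $\alpha_*(u_i)\in K_1(A')$. By Lemma~\ref{lem:cone}(i), this class of rank one has no Chern classes beyond the first. Therefore \eqref{eq:character} is equal to $\exp(v+t_1w_i+t_2w_j)$. Comparing the coefficients of $t_1t_2$, we find
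\[
\psi(u_iu_j)=w_iw_j .
\]
Thus $\psi$ is the exterior square of the map $u_i\mapsto w_i$, and its determinant is the square of the determinant of that map.

Since $\det(-\id)=-1$ in rank three, the two steps give $s'(\sigma(n))=s(n)$.
\end{proof}

\begin{dfn}
Let $a\in A_+$ and $g\in I_n$. We denote by $F_g(a)$ the supremum of the numbers $t>0$ for which there is a nonzero projection $e\in A$ with
\begin{equation}\label{eq:condition}
e\precsim(a-t)_+,\qquad[e]+g\ge0,
\end{equation}
where $\sup\varnothing=0$. For $a,b\in A_+$, we put
\[
\Delta_n(a,b):=\sup_{g\in I_n}\bigl(F_g(a)-F_g(b)\bigr).
\]
\end{dfn}

By \eqref{eq:perturbation}, each $F_g$ is $1$-Lipschitz, and so $\Delta_n$ is $1$-Lipschitz in each variable. Proposition~\ref{prop:components} gives
\begin{equation}\label{eq:invariance}
\Delta'_{\sigma(n)}\bigl(\alpha(a),\alpha(b)\bigr)=\Delta_n(a,b).
\end{equation}

\begin{lem}\label{lem:local}
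Let $a\in(A_m)_+$, $g\in I_n$ and $t>0$. Then \eqref{eq:condition} has a solution if and only if, for some $j\ge m$ such that $g$ is represented by a class $g_j\in K^0(X^n_j)$, there is a nonzero projection $e\in A^n_j$ with
\[
e\precsim\bigl(\varphi_{m,j}(a)|_{X^n_j}-t\bigr)_+\ \text{ in }A^n_j,\qquad[e]+g_j\ge0\ \text{ in }K^0(X^n_j).
\]
\end{lem}

\begin{proof}
A projection of $A$ is equivalent to one from a finite stage, and both conditions in \eqref{eq:condition} then hold at all sufficiently late stages. By simplicity the projection is eventually nonzero on $X^n_j$, so we can restrict it.

Conversely, regard $e\in A^n_j$ as an element of $A$. Then $e\precsim(a-t)_+$. At a late stage, $[e]+g$ is the sum of $p^*([e]+g_j)$, a combination of the bundles $E_i$ with non-negative coefficients, and the integer $-\rk_ng$ at $*$. The rank of the second term tends to infinity because $\tau(e)>0$. Hence $[e]+g\ge0$.
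\end{proof}

Let $e_*\in A_0=C(X_0)$ be the characteristic function of $\{*\}$. For a continuous function $f\colon Q\to[0,1]$, let $a_f\in A_0$ be the function which vanishes at $*$ and takes the value $f(q)$ at $(q,t)\in K_x$.

\begin{lem}\label{lem:value}
We have $\Delta_n(a_f,e_*)=f(x_n)$ for every $n\ge1$.
\end{lem}

\begin{proof}
Let $g\in I_n$ be the negative of the trivial line bundle. The characteristic function of $X^n_0$ shows that $F_g(a_f)\ge f(x_n)$. On the other hand, $[e_*]+g$ is not positive, by Lemma~\ref{lem:euler} with $m=0$ and $y=-1$. Hence $F_g(e_*)=0$, and $\Delta_n(a_f,e_*)\ge f(x_n)$.

For the opposite inequality, let $t>f(x_n)$ and $a:=(a_f-t)_+$. Put $\rho_i(b):=\sum_{l\le i}\rk\pi_l(b)$ for $b\in A_0$. Since $S_0=(*)$, we have $\rho_1(a)=0$ and $\rho_1(e_*)=1$. If $\rho_i(a)<\rho_i(e_*)$, then \eqref{eq:recursion} gives
\[
\rk\pi_{i+1}(a)\le(i+1)\bigl(1+\rho_i(a)\bigr)\le(i+1)\rho_i(e_*)\le\rk\pi_{i+1}(e_*).
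\]
By induction, $\rk\pi_i(a)\le\rk\pi_i(e_*)$ for all $i$. As $a$ vanishes on $X^n_0$, it follows from \eqref{eq:form} that $\varphi_{0,j}(a)\precsim\varphi_{0,j}(e_*)$ on $X^n_j$ for every $j$. By Lemma~\ref{lem:local}, every $g\in I_n$ with $F_g(a_f)>f(x_n)$ therefore satisfies $F_g(e_*)=1\ge F_g(a_f)$. This proves $\Delta_n(a_f,e_*)\le f(x_n)$.
\end{proof}

\begin{prop}\label{prop:positions}
Let $(n_k)$ and $(l_k)$ be sequences tending to infinity with $\beta(n_k)=\beta(l_k)$ and $s(n_k)=s(l_k)$. Then
\[
\dist(x_{n_k},x_{l_k})\to0\quad\Longleftrightarrow\quad\dist(x'_{\sigma(n_k)},x'_{\sigma(l_k)})\to0 .
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:signs} and \eqref{eq:invariance}, it suffices to show that the left-hand condition is equivalent to
\[
\Delta_{n_k}(a,b)-\Delta_{l_k}(a,b)\to0\quad\text{for all }a,b\in A_+ .
\]
The displayed condition implies the left-hand one by Lemma~\ref{lem:value}, applied to the coordinate functions of $Q$.

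For the converse, we may assume that $a,b\in(A_m)_+$ for some $m$. The hypotheses on $\beta$ and $s$ allow us to identify $X^{n_k}_j$ with $X^{l_k}_j$ for all $j$, together with the bundles and the bonding maps. Hence $A^{n_k}_j$ is identified with $A^{l_k}_j$, and $I_{n_k}$ with $I_{l_k}$. By \eqref{eq:form}, the distance between the two restrictions of $\varphi_{m,j}(a)$ does not depend on $j$; call it $\varepsilon_k(a)$. Lemma~\ref{lem:local} and \eqref{eq:perturbation} show that $|F_g(a)-F_h(a)|\le\varepsilon_k(a)$ whenever $g\in I_{n_k}$ corresponds to $h\in I_{l_k}$. Thus
\[
|\Delta_{n_k}(a,b)-\Delta_{l_k}(a,b)|\le\varepsilon_k(a)+\varepsilon_k(b).
\]
For large $k$, the two components of $X_m$ are just $\{n_k\}\times Y_m$ and $\{l_k\}\times Y_m$. Since $a$ and $b$ define continuous functions from $K_x$ to $\Gamma(Y_m,\operatorname{End}\xi_m)$, the right-hand side tends to zero.
\end{proof}

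\section{Compact spaces and first-order theories}\label{sec:spaces}

In this section, we code compact spaces by patterns and prove the main theorem.

Let $\mu$ be the product Lebesgue measure on $Q$. Put $Q_1:=\{q\in Q\mid q_1=0\}$ and $Q_2:=\{q\in Q\mid q_1=q_2=0\}$. We take the set $\mathcal{F}$ of nonempty closed subsets of $Q_2$, with the Hausdorff metric, as the standard Borel space of nonempty compact metrizable spaces. The following classical results will be used.
\begin{enumerate}[label=(\Alph*)]
\item (Anderson~\cite{Anderson}.) A homeomorphism between closed subsets of a face of a Hilbert cube extends to a homeomorphism of the cube.
\item (Oxtoby--Prasad~\cite{OxtobyPrasad}.) A nonatomic Borel probability measure on $Q$ which has full support and vanishes on $Q_1$ is carried to $\mu$ by a homeomorphism of $Q$ fixing $Q_1$ pointwise.
\item (von Neumann; see~\cite{Halmos}.) If two sequences $(y_i)$ and $(y'_i)$ in a compact metric space have the same cluster points, then the distance between $y_i$ and $y'_{\sigma(i)}$ tends to zero for some permutation $\sigma$.
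\end{enumerate}

\begin{lem}\label{lem:extension}
Every homeomorphism between members of $\mathcal{F}$ extends to a $\mu$-preserving homeomorphism of $Q$.
\end{lem}

\begin{proof}
Extend it to a homeomorphism $h$ of $Q_1$ by (A). Then apply (B) to the image of $\mu$ under the homeomorphism $\id\times h$ of $Q=[0,1]\times Q_1$, and compose.
\end{proof}

\begin{lem}\label{lem:matching}
Let $\nu$ be a Borel probability measure with full support on a compact connected metric space $C$. For each $k$, let $y^k$ and $z^k$ be tuples in $C$ of the same length, and suppose that the empirical measures of both sequences of tuples converge weakly to $\nu$. Then the entries of $y^k$ and $z^k$ can be matched so that the largest distance between matched entries tends to zero.
\end{lem}

\begin{proof}
Otherwise, by the marriage theorem, there are $\delta>0$ and, for infinitely many $k$, a subtuple $D_k$ of $y^k$ such that fewer than $|D_k|$ entries of $z^k$ lie within $\delta$ of $D_k$. Passing to a subsequence, we may assume that the underlying sets converge to a nonempty closed set $D$. Let $U$ be the open $\delta/2$-neighborhood of $D$. Weak convergence gives $\nu(U)\le\nu(D)$. Since $\nu$ has full support, $U=D$, and so $D=C$ by connectedness. But then all entries of $z^k$ are eventually within $\delta$ of $D_k$, a contradiction.
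\end{proof}

Let $C\subseteq[0,1]$ be the Cantor set, with its usual probability measure $\mu_C$. For $Z\in\mathcal{F}$, define $\gamma_Z\colon Q\times C\to Q_2$ by
\[
\gamma_Z(q,c):=\bigl(0,\ 0,\ c\cdot\dist(q,Z),\ q_1,\ q_2,\ \dots\bigr).
\]
Let $C_Z$ be the image of $\gamma_Z$, and $\nu_Z$ the image of $\mu\times\mu_C$. Thus $C_Z$ is the quotient of $Q\times C$ in which $\{q\}\times C$ is collapsed for each $q\in Z$. It is connected, and it is the support of $\nu_Z$.

The space $Z$ can be recovered from $C_Z$. Indeed, if $U$ ranges over the convex open neighborhoods of a point of $Z$, then the sets $\gamma_Z(U\times C)$ are connected and form a neighborhood base at the corresponding point. The rest of $C_Z$ is an open set homeomorphic to $(Q\setminus Z)\times C$, in which no connected subset has an interior point. So the points of $C_Z$ with a base of connected neighborhoods form a copy of $Z$.

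Split each interval $N_k$ into a set $N_k^+$ with $k$ elements and a set $N_k^-$ with $k^2$ elements, and let $s$ be $\pm1$ on $N_k^\pm$. Fix equidistributed sequences $(y_i)$ in $(Q,\mu)$ and $(z_i)$ in $(Q\times C,\mu\times\mu_C)$. Let $x^Z$ be the sequence whose terms are
\[
\gamma_Z(z_1),\dots,\gamma_Z(z_k)\ \text{ on }N_k^+,\qquad y_1,\dots,y_{k^2}\ \text{ on }N_k^-,
\]
and put $B_Z:=A(x^Z,s)$. As $x^Z$ is continuous in $Z$, the assignment $Z\mapsto B_Z$ is Borel by Lemma~\ref{lem:borel}.

\begin{thm}\label{thm:coding}
The algebras $B_Z$, $Z\in\mathcal{F}$, have isomorphic Elliott invariants and isomorphic Cuntz semigroups with the class of the unit, and they agree on every continuous homotopy invariant functor. Moreover, $B_Z\simeq B_{Z'}$ if and only if $Z$ and $Z'$ are homeomorphic.
\end{thm}

\begin{proof}
The Elliott invariants and the homotopy invariant functors agree by Proposition~\ref{prop:homotopy}. Since $|N_k^+|/|N_k|\to0$, the empirical measures of $x^Z|_{N_k}$ converge to $\mu$ for every $Z$. By Lemma~\ref{lem:matching}, there is a permutation $\sigma$ preserving each $N_k$ with $\dist(x^Z_n,x^{Z'}_{\sigma(n)})\to0$. Corollary~\ref{cor:isomorphism} gives $B_Z\simeq A(x^{Z'},s\circ\sigma^{-1})$. This algebra has the same Cuntz semigroup as $B_{Z'}$, by Proposition~\ref{prop:cuntz}.

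Suppose that $Z$ and $Z'$ are homeomorphic. By Lemma~\ref{lem:extension}, some $\mu$-preserving homeomorphism $h$ of $Q$ carries $Z$ onto $Z'$. Then $h\times\id_C$ descends to a homeomorphism $C_Z\to C_{Z'}$ carrying $\nu_Z$ to $\nu_{Z'}$. By the same lemma, the latter extends to a $\mu$-preserving homeomorphism $H$ of $Q$. Apply Lemma~\ref{lem:matching} to $H\circ x^Z$ and $x^{Z'}$, using $(C_{Z'},\nu_{Z'})$ on the sets $N_k^+$ and $(Q,\mu)$ on the sets $N_k^-$. We obtain a permutation $\sigma$ preserving every $N_k^\pm$ with $\dist(H(x^Z_n),x^{Z'}_{\sigma(n)})\to0$. Hence $B_Z\simeq B_{Z'}$ by Corollary~\ref{cor:isomorphism}.

Conversely, suppose that $B_Z\simeq B_{Z'}$, and let $\sigma$ be the associated permutation. It preserves each $N_k^+$ by Proposition~\ref{prop:signs}. Let $G\subseteq C_Z\times C_{Z'}$ be the Hausdorff limit of a subsequence of the finite sets
\[
\{(x^Z_n,x^{Z'}_{\sigma(n)})\mid n\in N_k^+\}.
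\]
Since $(z_i)$ is dense, $G$ projects onto both factors. By Proposition~\ref{prop:positions}, two points of $G$ have the same first coordinate if and only if they have the same second coordinate. Thus $G$ is the graph of a homeomorphism $C_Z\to C_{Z'}$, and so $Z$ is homeomorphic to $Z'$.
\end{proof}

It remains to make the theories agree. For this we hide $Z$ behind countable compact spaces which a given Borel invariant cannot tell apart. For countable discrete structures, write $\equiv_\gamma$ for agreement on the $L_{\infty\omega}$-sentences of quantifier rank at most $\gamma$. We need two more classical results.
\begin{enumerate}[label=(\Alph*),start=4]
\item (L\'opez-Escobar; see \cite[Theorem~16.8]{Kechris}.) Every isomorphism invariant Borel set of countable structures is defined by a sentence of $L_{\omega_1\omega}$.
\item (Karp~\cite{Karp}.) For every countable ordinal $\gamma$ there is a countable ordinal $\kappa\ge1$ with $\omega^\kappa\equiv_\gamma\omega^{\kappa+1}$ as linear orders.
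\end{enumerate}

\begin{lem}\label{lem:hiding}
Let $\Phi\colon\mathcal{F}\to\mathbb{R}^{\N}$ be a Borel map which is constant on homeomorphism classes. Then there is a Borel map $Z\mapsto\hat Z$ from $\mathcal{F}$ to itself such that $\Phi(\hat Z)$ does not depend on $Z$, and such that $\hat Z$ is homeomorphic to $\hat Z'$ if and only if $Z$ is homeomorphic to $Z'$.
\end{lem}

\begin{proof}
Fix a sequence $(v_i)$ in $Q$ whose even and odd subsequences are both dense, and embeddings $\iota_i\colon2^{\N}\to[4^{-i},2\cdot4^{-i}]$. For a linear order $L$ on $\N$, let $L^*\subseteq2^{\N}$ be the compact set of its initial segments. For a sequence $\bar L=(L_i)$ of such orders, put
\[
\Omega(\bar L):=(Q\times\{0\})\cup\bigcup_i\bigl(\{v_i\}\times\iota_i(L_i^*)\bigr).
\]
We regard this as a member of $\mathcal{F}$ through a fixed homeomorphism $Q\times[0,1]\simeq Q_2$. The map $\Omega$ is Borel, and the homeomorphism type of $\Omega(\bar L)$ depends only on the isomorphism types of the $L_i$.

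View $\bar L$ as a single structure, namely the disjoint union of the $L_i$ with a unary predicate for each of them. Then $\Phi\circ\Omega$ is Borel and isomorphism invariant. Apply (D) to the preimages of a countable base of $\mathbb{R}^{\N}$. We obtain a countable ordinal $\gamma$ such that $\bar L\equiv_\gamma\bar L'$ implies $\Phi(\Omega(\bar L))=\Phi(\Omega(\bar L'))$. Playing the Ehrenfeucht--Fra\"iss\'e game on each summand separately, we see that $\bar L\equiv_\gamma\bar L'$ whenever $L_i\equiv_\gamma L'_i$ for all $i$. Take $\kappa$ as in (E).

By \cite[Theorem~12.13]{Kechris}, we can choose in a Borel way a sequence $(w_k)$ whose set of cluster points is $Z$. Put $i_0:=0$, and let $i_k$ be the least even number greater than $i_{k-1}$ with $\dist(v_{i_k},w_k)<1/k$. Set $D_Z:=\{i_k\mid k\ge1\}$. The set of cluster points of $(v_i)_{i\in D_Z}$ is $Z$, and that of $(v_i)_{i\notin D_Z}$ is $Q$. Define $\hat Z:=\Omega(\bar L)$, where $L_i$ is a fixed copy of $\omega^{\kappa+1}$ if $i\in D_Z$ and a fixed copy of $\omega^\kappa$ otherwise. Then $Z\mapsto\hat Z$ is Borel and $\Phi(\hat Z)$ is constant.

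Each $L_i^*$ appears as a clopen subset of $\hat Z$, and is the ordinal space $\omega^{\kappa+1}+1$ or $\omega^\kappa+1$. Hence the scattered part of $\hat Z$ has one point of Cantor--Bendixson rank $\kappa+1$ for each $i\in D_Z$, and no others. These points accumulate exactly at $Z\times\{0\}$, so $\hat Z$ determines $Z$. Conversely, a homeomorphism $Z\to Z'$ extends to a homeomorphism $h$ of $Q$ by (A). Applying (C) twice, we find a permutation $\sigma$ with $\sigma(D_Z)=D_{Z'}$ and $\dist(h(v_i),v_{\sigma(i)})\to0$. Together, $h$ and $\sigma$ give a homeomorphism $\hat Z\to\hat Z'$.
\end{proof}

\begin{thm}\label{thm:main}
There is a Borel assignment $Z\mapsto A_Z$ of simple unital AH algebras with a unique trace to nonempty compact metrizable spaces, such that the following hold for all $Z$ and $Z'$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $A_Z$ and $A_{Z'}$ have isomorphic Elliott invariants, and they agree on every continuous homotopy invariant functor.
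\item $(\Cu(A_Z),[1])\simeq(\Cu(A_{Z'}),[1])$.
\item $A_Z$ and $A_{Z'}$ are elementarily equivalent.
\item $A_Z\simeq A_{Z'}$ if and only if $Z$ and $Z'$ are homeomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
The theory of a C*-algebra is determined by the values of a countable dense set of sentences. These values are Borel functions of the code, since the quantifiers can be restricted to a countable dense subset (see~\cite{FTT2}). Let $\Phi(Z)$ be the sequence of these values in $B_Z$. By Theorem~\ref{thm:coding}, $\Phi$ is constant on homeomorphism classes. Apply Lemma~\ref{lem:hiding} and put $A_Z:=B_{\hat Z}$. Then (iii) holds, and the other assertions follow from Lemma~\ref{lem:simple} and Theorem~\ref{thm:coding}.
\end{proof}

\begin{cor}\label{cor:complete}
Every orbit equivalence relation of a Borel action of a Polish group is Borel reducible to the isomorphism relation of the algebras $A_Z$, and so is the isomorphism relation of all separable C*-algebras. In particular, simple unital AH algebras with a unique trace cannot be classified by the Elliott invariant, the Cuntz semigroup and the theory, even together with an arbitrary isomorphism invariant Borel assignment of countable structures.
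\end{cor}

\begin{proof}
Every such orbit equivalence relation is Borel reducible to the homeomorphism relation of compact metrizable spaces~\cite{Zielinski}, and isomorphism of separable C*-algebras is Borel reducible to one of them~\cite{EFPRTT}. The last assertion holds because there are orbit equivalence relations which are not classifiable by countable structures~\cite{Hjorth}.
\end{proof}

\begin{rem}
By (i) and the classification theorem~\cite{CGSTW}, the algebras $A_Z\otimes\mathcal{Z}$ are all isomorphic. Thus a single classifiable algebra with a unique trace is the $\mathcal{Z}$-stabilization of a family of simple AH algebras of maximal complexity. Our proof of (iv) depends on perforation in $K_0$, and it does not decide Farah's question for algebras with weakly unperforated K-theory.
\end{rem}

\end{document}
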